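# The ball is the global attractor of the intersection body operator

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fish, Nazarov, Ryabogin and Zvavitch proved that the iterated intersection bodies $I^mK$ converge to the ball in Banach–Mazur distance when $K\subset\mathbb R^n$, $n\ge3$, is sufficiently close to the ball. We prove convergence for every star body, with the sharp rate $(3/(n+1))^m$. After normalization of the volume alone, the even iterates converge smoothly to an ellipsoid and the odd iterates to its polar. Convergence of the radial functions in $L^n$ holds for every star-shaped set of finite positive volume.

## 1. Introduction

Throughout, $n\ge3$. Let $B$ be the Euclidean unit ball of $\mathbb R^n$, $\omega_n$ its volume, and $S$ its boundary. A Borel function $u\ge0$ on $S$ is the radial function of the star-shaped set $K_u=\{tx:x\in S,\ 0\le t\le u(x)\}$. This set is a *star body* if $u$ is positive and continuous. Lutwak's intersection body $IK$ has radial function $\rho_{IK}(x)=\operatorname{vol}_{n-1}(K\cap x^\perp)$. We write
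$$d_{BM}(K,B)=\inf\{b/a:\ aE\subset K\subset bE,\ E\text{ a centered ellipsoid}\}.$$

### Previous results

- Fish, Nazarov, Ryabogin and Zvavitch [FNRZ] proved that $d_{BM}(I^mK,B)\to1$ for symmetric star bodies sufficiently close to $B$. Spektor [Sp] obtained the contraction ratio $3/(n+1)+o(1)$ in a Sobolev neighborhood of $B$.
- Milman, Shabelman and Yehudayoff [MSY] proved that a star body satisfies $I^2K=cK$ for some $c>0$ if and only if it is a centered ellipsoid.
- Lin [L, Theorem 1.2] gave a Lyapunov inequality, related to Boyd's power method [Bo]. Together with [MSY], it shows that periodic points of any period are ellipsoids.
- Alfonseca and Kim [AK] showed that $I^2K$ is close to an ellipsoid when $K$ is a symmetric convex body of revolution in high dimension.

These results do not determine the behavior of a general orbit. The space of star bodies modulo $GL(n)$ is not compact, and an orbit could conceivably degenerate into a union of several very different ellipsoids.

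### New results

Let $\mathcal H_j$ be the space of spherical harmonics of degree $j$, and put
$$\lambda=\frac3{n+1},\qquad \nu=\frac{15}{(n+1)(n+3)}.$$
Note that $\lambda^2<\nu<\lambda<1$.

**Theorem A.** *Let $K$ be a star-shaped set of finite positive volume. Let $\rho_m$ be the radial function of the dilate of $I^mK$ with volume $\omega_n$.*

*(i) There is a centered ellipsoid $E$ such that $\rho_{2m}\to\rho_E$ and $\rho_{2m+1}\to\rho_{E^\circ}$ in $L^n(S)$. After replacing $K$ by a linear image so that $E=B$, there is $Y\in\mathcal H_4$ with*
$$\rho_m=1+\lambda^mY+O(\nu^m)\quad\text{in }L^n(S).\tag{1.1}$$

*(ii) Suppose that $\rho_K\in L^r(S)$ for some $r>n$, as holds for every star body. Then for each $l$, the function $\rho_m$ belongs to $C^l(S)$ for large $m$, and (1.1) holds in $C^l(S)$. Moreover, for some $\kappa(K)\ge0$,*
$$\log d_{BM}(I^mK,B)=\kappa(K)\lambda^m+O(\nu^m).\tag{1.2}$$

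Radial functions that agree almost everywhere are identified. No symmetry, convexity or closeness to the ball is assumed.

**Theorem B.**

*(i) For each $\Gamma\ge1$ there is $C(n,\Gamma)$ such that $\log d_{BM}(I^mK,B)\le C(n,\Gamma)\lambda^m$ for all $m$ and all star bodies with $d_{BM}(K,B)\le\Gamma$. In particular, by John's theorem, one constant $C(n)$ serves for all origin-symmetric convex bodies.*

*(ii) The rate is sharp: $\kappa(K)>0$ for some smooth origin-symmetric convex body $K$.*

*(iii) Theorem A(ii) fails for $r=n$: there is a star-shaped set of finite volume all of whose iterates have essentially unbounded radial functions.*

### Method

We first show that a late iterate is close to a union of $k$ almost disjoint ellipsoids (Section 5). This is an analogue of Struwe's compactness theorem [St], and [MSY] identifies the pieces.

The main step is a one-sided Łojasiewicz inequality near such unions (Proposition 9). It forces the even iterates to form a Cauchy sequence, so that in fact $k=1$. This strategy is modeled on Brendle's work on the Yamabe flow [Br]. Here it works because the interaction of two distant ellipsoids exceeds the volume of their intersection by at least a logarithmic factor (Lemma 8).

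For the Euclidean Radon transform, an inverse theorem is due to Christ [C] and smoothness of critical points to Christ and Xue [CX]. We give short direct proofs of the versions we need. The use of polynomial approximation in Section 3, and the local step in Section 8, develop arguments of [FNRZ].

## 2. Preliminaries

Integrals over $S$ are taken with respect to the uniform probability measure. Put
$$q=n-1,\qquad p=n/q,\qquad \|\cdot\|=\|\cdot\|_{L^n(S)},$$
and let $L^n_+$ be the cone of nonnegative functions in $L^n(S)$. Then $|K_u|=\omega_n\|u\|^n$. Constants $c,C$, and those implied by $\asymp$, depend only on $n$ unless stated otherwise.

Let $Rf(x)$ be the mean of $f$ over $S\cap x^\perp$, and define
$$Tu=R(u^q),\qquad L=qR.$$
Then $\rho_{IK}=\omega_{n-1}T\rho_K$. We use the following known facts.

**(F1) Spectrum** [Gr, Lemma 3.4.7]. The operator $R$ is self-adjoint, preserves positivity, and is a contraction on every $L^r$. The operator $L$ vanishes on odd harmonics. For even $j$ it acts on $\mathcal H_j$ by
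$$\ell_j=(-1)^{j/2}\,q\,\frac{1\cdot3\cdots(j-1)}{(n-1)(n+1)\cdots(n+j-3)}.$$
Thus $\ell_0=q$, $\ell_2=-1$, $\ell_4=\lambda$ and $\ell_6=-\nu$. The numbers $|\ell_j|$ decrease and are $O(j^{-1/2})$, so $R$ maps the Sobolev space $H^s(S)$ boundedly into $H^{s+1/2}(S)$. We write $\Pi_j$ for the projection onto $\mathcal H_j$.

**(F2) Busemann's inequality** [Bu, P]. We have $\|Rf\|\le\|f\|_p$. For positive continuous $f$ this is the Busemann intersection inequality for star bodies. The general case follows by density and $|Rf|\le R|f|$. Hence $\|Tu\|\le\|u\|^q$, and $T$ is Lipschitz on bounded subsets of $L^n_+$.

**(F3) Linear covariance** [Ga, Theorem 8.1.6]. For $A\in SL(n)$ put
$$(Au)(x)=|A^{-1}x|^{-1}\,u\big(A^{-1}x/|A^{-1}x|\big),$$
so that $K_{Au}=AK_u$. Then $T(Au)=A^{-\top}Tu$. By a change of variables, this action preserves $\int F(u,v)$ whenever $F$ is positively homogeneous of degree $n$.

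Let $\mathcal E=\{A1:A\in SL(n)\}$ be the set of radial functions of centered ellipsoids of volume $\omega_n$. For $U\in\mathcal E$, the function $U^\circ:=TU$ is the radial function of the polar ellipsoid.

**(F4) Rigidity** [MSY, Theorem 1.1]. If $K$ is a star body and $I^2K=cK$ with $c>0$, then $K$ is a centered ellipsoid.

**(F5) Smooth truncations** [FNRZ, Appendix]. Let $\Theta:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. The operators $M_N=\sum_j\Theta(j/N)\Pi_j$ are bounded on $L^\infty(S)$ uniformly in $N$.

By (F1) and (F5), the operator $(1-M_N)R$ has norm $O(N^{-1/2})$ on $L^2$ and $O(1)$ on $L^\infty$. By interpolation and duality, it has norm $O(N^{-1/n})$ on $L^n$ and on $L^p$. In particular, **$R$ is compact on $L^p$**. Also, setting
$$e_N(u)=\min\{\|u-P\|:P\text{ a polynomial of degree at most }N\},$$
we have
$$e_N(Rf)\le CN^{-1/n}\|f\|\qquad(N\ge1).\tag{2.1}$$

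## 3. Smoothing

Put $[u]_\alpha=\sup_{j\ge0}q^{j\alpha}e_{q^j}(u)$. Since $\|\cdot\|_2\le\|\cdot\|$, summing over blocks of harmonics gives
$$\|u\|_{H^s}\le C_{s,\alpha}(\|u\|+[u]_\alpha)\qquad(\alpha>s\ge0).\tag{3.1}$$

**Lemma 1.** *For $u\in L^n_+$ and $M,N\ge1$,*
$$e_{qN}(Tu)\le C\Big[\big(\|u1_{\{u>M\}}\|+e_N(u)\big)^{n-2}+M^{n-2}N^{-1/n}\Big]e_N(u).$$

*Proof.* Write $u=P+\psi$ with $\deg P\le N$ and $\|\psi\|=e_N(u)$. Then $u^q=P^q+\psi F$, where $|F|\le C(u+|\psi|)^{n-2}$. We can therefore split $F=F_1+F_2$ with
$$|F_1|\le CM^{n-2},\qquad |F_2|\le C\big(u1_{\{u>M\}}+|\psi|\big)^{n-2}.$$
The function $R(P^q)$ is a polynomial of degree at most $qN$. To $R(\psi F_1)$ we apply (2.1). Finally, (F2) and Hölder's inequality give $\|R(\psi F_2)\|\le\|\psi\|\,\|F_2\|_{n/(n-2)}$. ∎

**Lemma 2.** *Let $u_0\in L^n_+$ and $u_m=T^mu_0$.*

*(a) If $u_0\in L^r$ with $n<r<\infty$, then $e_N(u_m)\le C_mN^{-m\gamma}$. Here $\gamma=\gamma(n,r)>0$, and $C_m$ depends only on $n,r,m$ and a bound for $\|u_0\|_r$.*

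*(b) If in addition the orbit is precompact in $L^n$, then $\limsup_m\|u_m\|_{H^s}<\infty$ for every $s$.*

*(c) If $u_2=u_0$, then $u_0$ is smooth, with no extra integrability assumption.*

*Proof.* (a) Interpolating (F2) with the $L^\infty$ bound shows that $R:L^{r/q}\to L^r$ is bounded. So every $u_m$ lies in $L^r$, and $\|u_m1_{\{u_m>M\}}\|\le C_mM^{-b}$ with $b=r/n-1$. Take
$$M=N^{1/(2nq)},\qquad\gamma=\min\Big(\frac1{2n},\frac b{2nq}\Big).$$
Splitting $u_0$ at height $M$ and using (2.1) and (F2), we get
$$e_N(u_1)\le CN^{-1/n}M^q+\|u_01_{\{u_0>M\}}\|^q\le C_1N^{-\gamma}.$$
If the claim holds for some $m\ge1$, the bracket in Lemma 1 for $u_m$ is $O(N^{-\gamma})$. So the claim holds for $m+1$.

(b), (c) Along a precompact orbit, $\|u_m1_{\{u_m>M\}}\|\to0$ as $M\to\infty$ and $e_N(u_m)\to0$ as $N\to\infty$, both uniformly in $m$. Given $\alpha>0$, choose first $M$ and then $N_0$ large in Lemma 1. This gives
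$$e_{qN}(u_{m+1})\le q^{-\alpha}e_N(u_m)\qquad(N\ge N_0,\ m\ge0).\tag{3.2}$$
Hence $[u_{m+1}]_\alpha\le\max([u_m]_\alpha,C')$, with $C'$ independent of $m$. In case (b), $[u_m]_\alpha$ is finite for some $m$ by (a), so it is bounded from then on. In case (c), the orbit is finite, and iterating (3.2) for $\max(e_N(u_0),e_N(u_1))$ gives $[u_0]_\alpha<\infty$. Since $\alpha$ is arbitrary, (3.1) proves both statements. ∎

**Corollary 3.** *If $0\ne u\in L^n_+$ and $T^2u=u$, then $u\in\mathcal E$.*

*Proof.* By Lemma 2(c), $u$ and $v=Tu$ are smooth. Fix $x_0$ with $u(x_0)>0$. Given $x\in S$, choose $\xi\in S$ orthogonal to both $x$ and $x_0$. Then $v(\xi)>0$, and hence $u(x)=Tv(x)>0$. So $K_u$ is a star body. By (F4), $u=aU$ with $a>0$ and $U\in\mathcal E$. Finally $a^{q^2}=a$ gives $a=1$. ∎

## 4. The energy

For $u,v\in L^n_+$ define
$$d(u,v)=\|u^{n/2}-v^{n/2}\|_2,\qquad D(u,v)=\int\big(qu^n+v^n-nu^qv\big).$$
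For numbers $a,b\ge0$,
$$(a^{n/2}-b^{n/2})^2\asymp\max(a,b)^{n-2}(a-b)^2\asymp qa^n+b^n-na^qb.\tag{4.1}$$
Indeed, all three expressions are homogeneous of degree $n$, are positive for $a\ne b$, and vanish to exactly second order at $a=b>0$. Consequently
$$D(u,v)\asymp d(u,v)^2,\qquad c\|u-v\|^n\le d(u,v)^2\le C(\|u\|+\|v\|)^{n-2}\|u-v\|^2.\tag{4.2}$$

Define the energy
$$J(u,v)=q\|u\|^n+q\|v\|^n-n\int v^q\,Tu.$$
It is symmetric in $u,v$ and invariant under $(u,v)\mapsto(Au,A^{-\top}v)$. Using $\int v^qTu=\int u^qTv$, we find
$$J(u,v)-J(v,Tv)=D(u,Tv).\tag{4.3}$$

**Lemma 4.** *Let $0\ne\rho\in L^n_+$. There is $a>0$ such that the orbit $u_m=T^m(a\rho)$ satisfies $\|u_m\|^n\to V$ for some $V\in[1,\infty)$. For this orbit, $J_m:=J(u_m,u_{m+1})$ decreases to $(n-2)V$, and*
$$J_m-J_{m+1}\asymp d(u_m,u_{m+2})^2.\tag{4.4}$$
*In particular, $\|u_{m+2}-u_m\|\to0$.*

*Proof.* No $u_m$ vanishes, because $\int Tu=\int u^q$. The ratios $b_m=\|u_{m+1}\|/\|u_m\|^q$ lie in $(0,1]$ and do not depend on $a$. As in [Bo], they are nondecreasing, since
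$$\|u_{m+1}\|^n=\int u_{m+1}^qTu_m=\int u_m^qu_{m+2}\le\|u_m\|^q\|u_{m+2}\|.$$
Choose $a$ so that the identity
$$\log\|u_m\|=-\sum_{j\ge0}q^{-j-1}\log b_{m+j}$$
holds for $m=0$. By induction it holds for all $m$. Its right side is nonnegative and nonincreasing, which gives the limit $V$. The remaining statements follow from $J_m=q\|u_m\|^n-\|u_{m+1}\|^n$, (4.3) and (4.2). ∎

## 5. Decomposition into ellipsoids

A set with a large intersection body overlaps substantially with an ellipsoid of the same volume.

**Lemma 5.** *For each $\varepsilon\in(0,1]$ there is $c_\varepsilon>0$ with the following property. If $u\in L^n_+$, $\|u\|=1$ and $\|Tu\|\ge\varepsilon$, then $\|\min(u,U)\|\ge c_\varepsilon$ for some $U\in\mathcal E$.*

*Proof.* By approximation in $L^n$, we may assume that $u$ is positive and continuous. Let $v=Tu/\|Tu\|$. Let $\mathbf x,\mathbf y$ be independent uniform random points of $K_u$ and $K_v$, both of which have volume $\omega_n$. By Cauchy–Schwarz and Plancherel,
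$$\big|\mathbb E\,e^{-it\,\mathbf x\cdot\mathbf y}\big|=\omega_n^{-2}\Big|\int_{K_v}\widehat{1_{K_u}}(ty)\,dy\Big|\le\min(1,C|t|^{-n/2})\le C|t|^{-3/2}.$$
Therefore $\mathbf x\cdot\mathbf y$ has a continuous density $g$, and
$$|g(s)-g(0)|\le C\int_{\mathbb R}\min(1,|st|)\,|t|^{-3/2}dt\le C|s|^{1/2}.$$
By dominated convergence and polar coordinates,
$$g(0)=\lim_{s\downarrow0}\frac{\mathbb P(|\mathbf x\cdot\mathbf y|\le s)}{2s}=\omega_n^{-2}\int_{K_v}\frac{\operatorname{vol}_{n-1}(K_u\cap y^\perp)}{|y|}\,dy=c\int v^qTu\ge c\varepsilon.$$
It follows that $\mathbb P(|\mathbf x\cdot\mathbf y|\le1)\ge\eta:=c\varepsilon^3$.

Take independent copies $\mathbf y_0,\dots,\mathbf y_n$ of $\mathbf y$, and let $Z=\{x:|x\cdot\mathbf y_j|\le1\text{ for all }j\}$. By Fubini's theorem and Jensen's inequality,
$$\mathbb E\,|K_u\cap Z|\ge\omega_n\eta^{n+1}.$$

Let $\Delta$ be the largest absolute determinant of $n$ of these $n+1$ vectors. By Cramer's rule, the vector $\mathbf y_j$ omitted from a maximal determinant lies in $\sum_{i\ne j}[-1,1]\mathbf y_i$, a set of volume $2^n\Delta$. Conditioning on the other $n$ vectors and summing over $j$, we get
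$$\mathbb P(\Delta\le\delta)\le(n+1)2^n\delta/\omega_n.$$
Choose $\delta$ so that the right side equals $\eta^{n+1}/2$. Then some outcome has both $\Delta>\delta$ and $|K_u\cap Z|\ge\omega_n\eta^{n+1}/2$.

For that outcome, $Z$ lies in a centered parallelepiped of volume at most $2^n/\delta$. Hence $Z\subset tK_U$ for some $U\in\mathcal E$, with $t=t(n,\varepsilon)\ge1$. Therefore
$$\|\min(u,U)\|^n\ge t^{-n}\|\min(u,tU)\|^n\ge t^{-n}\eta^{n+1}/2.\qquad∎$$

**Proposition 6.** *Let $u_m,v_m$ be bounded sequences in $L^n_+$ with*
$$\|v_m-Tu_m\|+\|u_m-Tv_m\|\to0.\tag{5.1}$$
*Along a subsequence, $\|u_m\|^n$ converges to an integer $k\ge0$, and there are $U_{m,1},\dots,U_{m,k}\in\mathcal E$ such that*
$$\Big\|u_m-\sum_jU_{m,j}\Big\|\to0,\qquad\Big\|v_m-\sum_jU_{m,j}^\circ\Big\|\to0,\qquad\|\min(U_{m,i},U_{m,j})\|\to0\quad(i\ne j).\tag{5.2}$$

*Proof.* We pass to subsequences freely. Assume $\|u_m\|^n\to V$, and argue by induction on $\lfloor V\rfloor$. If $V=0$, then $v_m\to0$ as well, and we take $k=0$.

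Let $V>0$. Since $\|u_m\|\le\|Tu_m\|^q+o(1)$, Lemma 5 applies to $u_m/\|u_m\|$ with a fixed $\varepsilon$. The hypothesis and the conclusion are invariant under $(u_m,v_m)\mapsto(A_mu_m,A_m^{-\top}v_m)$. So we may assume that $\|\min(u_m,1)\|$ is bounded away from zero.

Since $R$ is compact on $L^p$, we may assume that $Tu_m$ and $Tv_m$ converge in $L^p$. By (5.1), we may then assume that $u_m\to u$ and $v_m\to v$ almost everywhere. Here $u,v\in L^n_+$ by Fatou's lemma, and $u\ne0$ by bounded convergence. The bounded sequences $u_m^q,v_m^q$ converge weakly in $L^p$ to $u^q,v^q$. Thus $v=Tu$ and $u=Tv$. By Corollary 3 and one more linear map, we may assume $u=v=1$.

Put $u_m'=u_m1_{\{u_m>2\}}$ and $v_m'=v_m1_{\{v_m>2\}}$. The functions $u_m-u_m'$ are bounded by $2$, tend to $1$ almost everywhere, and vanish where $u_m'\ne0$. Hence, with errors in $L^n$,
$$u_m=1+u_m'+o(1),\qquad Tu_m=1+Tu_m'+o(1),$$
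and likewise for $v_m$. Also $\|u_m'\|^n\to V-1$. In particular $V\ge1$, which settles the base case.

The pair $(u_m',v_m')$ satisfies (5.1), so by induction it has a decomposition (5.2). Since $u_m'\to0$ almost everywhere, its ellipsoids satisfy
$$\|\min(1,U_{m,j})\|\le\|\min(1,u_m')\|+o(1)\to0.$$
Adding the constant function $1$ to the list completes the proof. ∎

## 6. The energy inequality

### One ellipsoid

**Lemma 7.** *There is $\delta>0$ with the following property. Let $u,v\in L^n_+$ and $U\in\mathcal E$ satisfy $d(u,U)+d(v,U^\circ)\le\delta$. Put $\zeta=d(v,Tu)+d(u,Tv)$. Then there is $W\in\mathcal E$, with $\frac12U\le W\le2U$ and $\frac12U^\circ\le W^\circ\le2U^\circ$, such that*
$$\|Tu-W^\circ\|+\|Tv-W\|\le C\zeta,\qquad|J(u,v)-(n-2)|\le C\zeta^2.$$

*Proof.* By (F3), assume $U=1$. Let $W$ minimize $d(u,\cdot)$ on the compact set $\{W\in\mathcal E:\frac12\le W\le2\}$. Polarity gives $\frac12\le W^\circ\le2$.

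We have $d(W,1)\le2\delta$. By compactness, $W$ and $W^\circ$ tend to $1$ uniformly as $\delta\to0$. So for small $\delta$, the function $W$ is a local minimizer on $\mathcal E$, and
$$\tau:=d(u,W)+d(v,W^\circ)$$
is as small as we wish. Applying (F3) again, we may assume $W=1$.

Put $\phi=u^{n/2}-1$ and $\psi=v^{n/2}-1$, so that $\tau=\|\phi\|_2+\|\psi\|_2$. For symmetric traceless $Q$, let $W_t(x)=|e^{tQ}x|^{-1}$. Differentiating
$$d(u,W_t)^2=\|u\|^n+1-2\int u^{n/2}W_t^{n/2}$$
at $t=0$ gives $\int u^{n/2}\,(Qx\cdot x)=0$. That is, $\phi\perp\mathcal H_2$.

Let $\beta=2/p\in[4/3,2)$. For $t\ge-1$ we have $|(1+t)^\beta-1-\beta t|\le C|t|^\beta$. Since $u^q=(1+\phi)^\beta$,
$$\|u^q-1-\beta\phi\|_p\le C\tau^{4/3},\qquad\|u^q-1\|_p\le C\tau.\tag{6.1}$$
By (F2), the function $h=Tu-1$ satisfies
$$\|h-\beta R\phi\|\le C\tau^{4/3},\qquad\|h\|\le C\tau.\tag{6.2}$$
Next,
$$\big|(1+h)^{n/2}-1-\tfrac n2h\big|\le C\big(|h|^{3/2}+|h|^{n/2}\big).$$
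Because $n\ge3$, the right side has $L^2$ norm at most $C\tau^{3/2}$. As $n\beta/2=q$, we obtain
$$\|(Tu)^{n/2}-1-L\phi\|_2\le C\tau^{4/3}.$$
The same estimates hold for $v$ and $\psi$. Therefore
$$\|\psi-L\phi\|_2+\|\phi-L\psi\|_2\le\zeta+C\tau^{4/3}.$$
In particular, $\|\phi-L(L\phi)\|_2\le C(\zeta+\tau^{4/3})$. By (F1), $1-L\circ L$ is boundedly invertible on $\mathcal H_2^\perp$. This bounds $\|\phi\|_2$ and then $\|\psi\|_2$, giving $\tau\le C(\zeta+\tau^{4/3})$. For small $\delta$ we conclude that $\tau\le C\zeta$.

The first assertion now follows from (6.2) and its analogue for $v$. For the second, expand to get
$$J(u,v)-(n-2)=D(u,1)+D(v,1)-n\int(v^q-1)R(u^q-1).$$
By (4.2), (F2) and (6.1), each term is $O(\tau^2)$. ∎

### Two ellipsoids

For $U,W\in\mathcal E$ put $\mu(U,W)=\|\min(U,W)\|^n=|K_U\cap K_W|/\omega_n$.

**Lemma 8.** *Let $U,W\in\mathcal E$ and $\mu=\mu(U,W)$. Then $\mu(U^\circ,W^\circ)\asymp\mu$. Moreover, for all $f,g\in L^n_+$ and $1\le\Lambda\le\mu^{-1/n}$,*
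$$\mu\log\Lambda\le C\int f^qg+C\Lambda^n\big(\|f-U\|+\|g-W\|\big)^n.\tag{6.3}$$

*Proof.* By (F3), assume $U=1$. Let $a_1\le\dots\le a_n$ be the semiaxes of $K_W$, so that $\prod a_i=1$. Comparing the two ellipsoids with coaxial boxes gives
$$\|\min(1,tW)\|^n\asymp\prod_i\min(1,ta_i)\qquad(t>0).$$
The first claim follows from $\prod\min(1,a_i^{-1})=\prod\min(1,a_i)$.

Since $a_1\le1$, we also have $\mu\ge ca_1^n$. For $1\le t\le\Lambda$ this gives $ta_1\le C$, and so $\min(1,ta_1)\ge ct\min(1,a_1)$. The other factors are nondecreasing in $t$. Hence
$$ct\mu\le\|\min(U,tW)\|^n\le2^n\|\min(f,tg)\|^n+2^n\Lambda^n\big(\|f-U\|+\|g-W\|\big)^n.$$
Integrate this against $t^{-2}dt$ over $[1,\Lambda]$, and use the identity
$$\int_0^\infty\min(a,tb)^n\,\frac{dt}{t^2}=p\,a^qb\qquad(a,b\ge0).\qquad∎$$

### Any number of ellipsoids

**Proposition 9.** *Let $u_m\in L^n_+$, $v_m=Tu_m$ and $w_m=Tv_m$. Suppose that (5.2) holds with $k\ge1$. Then for all large $m$,*
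$$J(u_m,v_m)\le(n-2)k+C(n,k)\,d(u_m,w_m)^2.$$

*Proof.* For $k=1$ this follows from Lemma 7, so let $k\ge2$. We suppress the index $m$ and allow constants to depend on $k$.

*Step 1: splitting the energy.* Partition $S$ into Borel sets $\Omega_1,\dots,\Omega_k$ such that $U_j=\max_iU_i$ on $\Omega_j$. Likewise, partition $S$ into sets $\Omega_j'$ such that $U_j^\circ=\max_iU_i^\circ$ on $\Omega_j'$. Put $\mu=\max_{i\ne j}\mu(U_i,U_j)$, which tends to $0$. By the first part of Lemma 8,
$$\|U_j1_{S\setminus\Omega_j}\|^n+\|U_j^\circ1_{S\setminus\Omega_j'}\|^n\le C\mu.\tag{6.4}$$

Let $f_j=u1_{\Omega_j}$ and $g_j=v1_{\Omega_j'}$. By (5.2) and (6.4), $f_j-U_j\to0$ and $g_j-U_j^\circ\to0$ in $L^n$. Consequently
$$\zeta:=\sum_j\big(d(g_j,Tf_j)+d(f_j,Tg_j)\big)\to0.$$
For large $m$, Lemma 7 applies to each pair $(f_j,g_j)$. It gives $W_j\in\mathcal E$, with $W_j$ and $W_j^\circ$ within a factor $2$ of $U_j$ and $U_j^\circ$, such that
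$$\|Tf_j-W_j^\circ\|+\|Tg_j-W_j\|\le C\zeta.\tag{6.5}$$

Since the pieces are disjointly supported, $v=\sum_jTf_j$ and $w=\sum_jTg_j$. Define
$$y=\sum_j1_{S\setminus\Omega_j'}Tf_j\le v,\qquad z=\sum_j1_{S\setminus\Omega_j}Tg_j\le w.$$
By self-adjointness of $R$, the interaction $X=\sum_{i\ne j}\int g_i^qTf_j\ge0$ satisfies
$$X=\int v^qy=\int u^qz.$$
Lemma 7 now gives, for some $C_0=C_0(n,k)$,
$$J(u,v)=\sum_jJ(f_j,g_j)-nX\le(n-2)k+C_0\zeta^2-nX.\tag{6.6}$$
It therefore suffices to prove that $C_0\zeta^2\le X+Cd(u,w)^2$.

*Step 2: an upper bound for $\zeta$.* On $\Omega_j'$ we have $g_j-Tf_j=y$. Off $\Omega_j'$ we have $g_j=0$ and $Tf_j\le y$. Thus $|g_j-Tf_j|\le y$ everywhere. Both $g_j$ and $Tf_j$ are at most $v$, so (4.1) gives
$$d(g_j,Tf_j)^2\le C\int v^{n-2}y^2.$$
In the same way, $d(w1_{\Omega_j},Tg_j)^2\le C\int w^{n-2}z^2$. Also $d(f_j,w1_{\Omega_j})\le d(u,w)$.

Where $w\le2u$ we have $w^{n-2}z^2\le Cu^{n-2}z^2$. Where $w>2u$ we have $w^{n-2}z^2\le w^n\le C(w^{n/2}-u^{n/2})^2$. Hence
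$$\zeta^2\le C\int v^{n-2}y^2+C\int u^{n-2}z^2+Cd(u,w)^2.$$
For $a,b\ge0$ and $t>0$ we have $a^{n-2}b^2\le ta^qb+t^{2-n}b^n$, as one sees by separating the cases $b\le ta$ and $b>ta$. Moreover, (6.4) and (6.5) give $\|y\|^n+\|z\|^n\le C(\mu+\zeta^n)$. So for every $\varepsilon>0$,
$$\zeta^2\le\varepsilon X+C_\varepsilon(\mu+\zeta^n)+Cd(u,w)^2.\tag{6.7}$$

*Step 3: a lower bound for $X$.* Choose $i\ne j$ with $\mu(U_i,U_j)=\mu$. Every point lies outside at least one of $\Omega_i'$ and $\Omega_j'$. So at every point, at least one of $Tf_i,Tf_j$ is at most $y$, and both are at most $v$. Therefore
$$\int(Tf_i)^q\,Tf_j\le\int v^qy=X.$$
We have $\mu(W_i^\circ,W_j^\circ)\asymp\mu\to0$. Apply (6.3) to the functions $Tf_i,Tf_j$ and the ellipsoids $W_i^\circ,W_j^\circ$, and use (6.5). For each fixed $\Lambda>1$ and all large $m$, this gives
$$\mu\log\Lambda\le CX+C\Lambda^n\zeta^n.\tag{6.8}$$

*Step 4: absorption.* Fix $\varepsilon=1/(4C_0)$. Then fix $\Lambda$ so large that (6.7) and (6.8) give
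$$\zeta^2\le2\varepsilon X+C\zeta^n+Cd(u,w)^2.$$
Since $n>2$ and $\zeta\to0$, we have $C\zeta^n\le\zeta^2/2$ for large $m$. Thus $C_0\zeta^2\le X+Cd(u,w)^2$, as required. ∎

## 7. Proof of Theorem A

Let $u_m$, $V$ and $J_m$ be given by Lemma 4 for $\rho=\rho_K$. Then $\rho_m=u_m/\|u_m\|$. In this section, constants may depend on $K$.

### Convergence

We claim that, for some $C>1$ and all large $m$,
$$J_m-(n-2)V\le C(J_m-J_{m+1}).\tag{7.1}$$
Otherwise there are indices $m_i\to\infty$ at which (7.1) fails with $C=i$. The pairs $(u_{m_i},u_{m_i+1})$ satisfy (5.1) by Lemma 4. By Proposition 6, a subsequence satisfies (5.2) with $k=V\ge1$. Proposition 9 and (4.4) then give (7.1) along that subsequence with a fixed constant. This is a contradiction.

By (7.1), the nonnegative sequence $J_m-(n-2)V$ eventually shrinks at each step by the factor $1-1/C$ or better. By (4.4) and (4.2), $\|u_{m+2}-u_m\|$ decays exponentially. Hence $u_{2m}$ converges exponentially fast in $L^n$ to some $U$ with $T^2U=U$ and $\|U\|\ge1$. Corollary 3 gives $U\in\mathcal E$. Since $T$ is locally Lipschitz, $u_{2m+1}\to U^\circ$ exponentially fast.

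After a linear change of $K$, we may assume $U=1$.

### The expansion in $L^n$

Put $h_m=u_m-1$. Then
$$h_{m+1}=Lh_m+\chi_m,\qquad\chi_m=\sum_{i=2}^q\binom qiR(h_m^i).$$
By (F2), $\|R(h^i)\|\le\|h\|^i$ for $i\le q$. So $\|\chi_m\|\le C\|h_m\|^2$.

Suppose that $\|h_m\|=O(\theta^m)$ for some $\theta\in[\lambda,1)$. Let $\Pi'=1-\Pi_0-\Pi_2-\Pi_4$. We solve the recurrence backwards from infinity in degrees $0$ and $2$, and forwards in the other degrees:
$$\Pi_jh_m=-\sum_{i\ge0}\ell_j^{-i-1}\Pi_j\chi_{m+i}=O(\theta^{2m})\qquad(j=0,2),$$
$$\Pi_4h_m=\lambda^m\Big(\Pi_4h_0+\sum_{i<m}\lambda^{-i-1}\Pi_4\chi_i\Big),$$
$$\Pi'h_m=L^m\Pi'h_0+\sum_{i<m}L^{m-1-i}\Pi'\chi_i.$$
The operator $\Pi'$ is bounded on $L^n(S)$. For $i\ge1$, (F2) and (F1) give
$$\|L^i\Pi'f\|\le q\|L^{i-1}\Pi'f\|_2\le q\nu^{i-1}\|f\|.$$
It follows that $\|h_m\|=O(\max(\lambda,\theta^2)^m)$, provided $\theta^2\ne\lambda$.

By the exponential convergence already proved, we can start with an admissible $\theta$ such that $\theta^{2^j}\ne\lambda$ for all $j$. Finitely many repetitions give $\|h_m\|=O(\lambda^m)$.

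Now use the three formulas with $\theta=\lambda$. Since $\lambda^2<\nu$,
$$h_m=\lambda^mY+O(\nu^m),\qquad Y=\Pi_4h_0+\sum_{i\ge0}\lambda^{-i-1}\Pi_4\chi_i.$$
Finally, $\|u_m\|^n=1+n\Pi_0h_m+O(\|h_m\|^2)=1+O(\lambda^{2m})$. So dividing by $\|u_m\|$ does not affect the expansion. This proves (i).

### Smooth convergence

Assume $\rho_K\in L^r$ with $r>n$; we may take $r$ finite. The orbit converges in $L^n$, so Lemma 2(b) shows that $h_m$ is eventually bounded in every $H^s$.

Interpolate these bounds with $\|h_m\|_2=O(\lambda^m)$. Since $\sqrt\nu>\lambda$, we get $\|h_m\|_{H^s}=O(\nu^{m/2})$ for every $s$. The space $H^s$ is an algebra for $s>(n-1)/2$, so $\|\chi_m\|_{H^s}=O(\nu^m)$ for every $s$.

The remainder $\tilde h_m=h_m-\lambda^mY$ satisfies $\tilde h_{m+1}=L\tilde h_m+\chi_m$. By (F1),
$$\|\tilde h_{m+1}\|_{H^{s+1/2}}\le C_s\|\tilde h_m\|_{H^s}+O(\nu^m).$$
Induction from $s=0$ gives $\|\tilde h_m\|_{H^s}=O(\nu^m)$ for all $s$. Sobolev embedding yields (1.1) in every $C^l$.

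### The Banach–Mazur distance

Write $\operatorname{osc}=\max-\min$, and put
$$\mathcal N(\varphi)=\min_{P\in\mathcal H_2}\operatorname{osc}(\varphi-P).$$
This is a seminorm on $C(S)$ and a norm on $\mathcal H_4$. We claim that, for continuous $\varphi$ with $\|\varphi\|_\infty\le1/2$,
$$\log d_{BM}(K_{1+\varphi},B)=\mathcal N(\varphi)+O(\|\varphi\|_\infty^2),\tag{7.2}$$
with a constant depending only on $n$.

Indeed, the left side is the infimum of $\operatorname{osc}\big(\log(1+\varphi)+\log|e^Qx|\big)$ over symmetric traceless $Q$. The oscillation of $\log|e^Qx|$ is at least $\|Q\|_{op}$. Comparison with $Q=0$ shows that only matrices with $\|Q\|_{op}\le C\|\varphi\|_\infty$ matter. For these, $\log|e^Qx|=Qx\cdot x+O(\|\varphi\|_\infty^2)$, and (7.2) follows.

Combining (7.2) with (1.1) gives (1.2), with $\kappa(K)=\mathcal N(Y)$. ∎

## 8. Proof of Theorem B

### A local step

Let $\varphi\in H^n(S)$, with $\varepsilon=\|\varphi\|_{H^n}$ small. Write $\Pi_2\varphi=Qx\cdot x$ with $Q$ symmetric and traceless, and let $A=e^{-Q}$. Then $A1=1-\Pi_2\varphi+O(\varepsilon^2)$ in $H^n$.

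The operator $f\mapsto Af-f$ has norm $O(1)$ on $H^n$. It has norm $O(\varepsilon)$ from $H^n$ to $H^{n-1}$, because the action of $e^{-tQ}$ is generated by a first-order differential operator whose smooth coefficients are linear in $Q$. By interpolation, $\|A\varphi-\varphi\|_{H^{n-1/2}}\le C\varepsilon^{3/2}$. Therefore
$$\frac{A(1+\varphi)}{1+\Pi_0\varphi}=1+(1-\Pi_0-\Pi_2)\varphi+O(\varepsilon^{3/2})\quad\text{in }H^{n-1/2}.$$
Apply $T$ to the left side and call the result $1+\tilde\varphi$. The body $K_{1+\tilde\varphi}$ is a linear image of $IK_{1+\varphi}$. Since $H^{n-1/2}$ is an algebra and $R$ gains half a derivative,
$$\tilde\varphi=L(1-\Pi_0-\Pi_2)\varphi+O(\varepsilon^{3/2})\quad\text{in }H^n.\tag{8.1}$$

Iterate this step from $\varphi_0$, and put $\varepsilon_m=\|\varphi_m\|_{H^n}$. The linear operator in (8.1) has norm $\lambda$, so
$$\varepsilon_{m+1}\le\lambda\varepsilon_m(1+C\varepsilon_m^{1/2}).$$
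If $\varepsilon_0<\delta$ for a sufficiently small $\delta=\delta(n)$, then $\varepsilon_m$ decays geometrically and $\prod_m(1+C\varepsilon_m^{1/2})\le2$. Hence
$$\varepsilon_m\le2\varepsilon_0\lambda^m,\qquad\log d_{BM}(I^mK_{1+\varphi_0},B)\le C\varepsilon_0\lambda^m.\tag{8.2}$$

### Proof of (i)

After a linear map, $1\le\rho_K\le2\Gamma$. Then $1\le T^m\rho_K\le(2\Gamma)^{q^m}$, which controls any fixed number of initial steps.

By Lemma 2(a) and (3.1), there is $j$ such that the functions $T^j\rho_K$, for all these $K$, form a bounded subset of $H^{n+1}$. Its closure $\mathcal C$ in $H^n$ is compact and consists of positive continuous functions.

For each $\rho\in\mathcal C$, Theorem A(ii) provides an index $m$, a number $a>0$ and a matrix $A\in SL(n)$ with $\|aAT^m\rho-1\|_{H^n}<\delta$. By continuity, the same $m,a,A$ work on an $H^n$-neighborhood of $\rho$. Finitely many such neighborhoods cover $\mathcal C$. So every orbit under consideration enters the range of (8.2), up to a linear map, within a number of steps bounded in terms of $n$ and $\Gamma$. This proves (i).

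### Proof of (ii)

Take a small nonzero $\varphi_0\in\mathcal H_4$. Then $K=K_{1+\varphi_0}$ is a smooth origin-symmetric convex body. By (8.1) and (8.2),
$$\|\varphi_m-\lambda^m\varphi_0\|_{H^n}\le C\sum_{i<m}\lambda^{m-1-i}(\varepsilon_0\lambda^i)^{3/2}\le C\varepsilon_0^{3/2}\lambda^m.$$
Now (7.2) gives
$$\kappa(K)\ge\mathcal N(\varphi_0)-C\varepsilon_0^{3/2}\ge c\varepsilon_0-C\varepsilon_0^{3/2}>0.$$

### Proof of (iii)

Let $U_j\in\mathcal E$ have semiaxes $e^{j^2},e^{-j^2},1,\dots,1$, and let $\rho=\sum_{j\ge1}2^{-j}U_j\in L^n_+$. By monotonicity, $T^m\rho\ge2^{-jq^m}T^mU_j$. The function $T^mU_j$ is $U_j$ or $U_j^\circ$, so it is continuous with maximum $e^{j^2}$. Letting $j\to\infty$ shows that $T^m\rho$ is essentially unbounded for every $m$. ∎
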